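\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exemple}[theo]{Example}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\newcommand{\CM}{\mathbb C}
\newcommand{\Gb}{\mathbf G}\newcommand{\Lb}{\mathbf L}\newcommand{\Mb}{\mathbf M}
\newcommand{\Tb}{\mathbf T}\newcommand{\Hb}{\mathbf H}\newcommand{\Zb}{\mathbf Z}
\newcommand{\Bb}{\mathbf B}\newcommand{\qb}{\mathbf q}
\newcommand{\AC}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\DC}{\mathcal D}
\newcommand{\FC}{\mathcal F}\newcommand{\MC}{\mathcal M}\newcommand{\PC}{\mathcal P}
\newcommand{\SC}{\mathcal S}\newcommand{\TC}{\mathcal T}\newcommand{\ZC}{\mathcal Z}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\eu}{\mathrm{eu}}\newcommand{\un}{\mathrm{u}}
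\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ch}{ch}
\newcommand{\boite}[1]{\begin{center}\fbox{\begin{minipage}{0.88\textwidth}#1\end{minipage}}\end{center}}
\newcommand{\fact}[2]{\par\medskip\noindent{\bf Fact #1.} {\it #2}\par\medskip}
\newcommand{\finl}{~$\blacksquare$}

\begin{document}

\title{Unipotent characters and fixed points in Calogero--Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bonnaf\'e's conjectures comparing the $d$-Harish-Chandra theory of a finite reductive group with the Calogero--Moser space of its Weyl group. The fixed locus of a root of unity determines the parameters of the cyclotomic Hecke algebras and the distribution of each series into families. We deduce a classification of the symplectic leaves in the exceptional types.
\end{abstract}

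\maketitle

Let $\Gb$ be a connected reductive group defined over $\mathbb F_q$, with Frobenius endomorphism $F$ and Weyl group $W$, and let $d\ge 1$. Brou\'e, Malle and Michel \cite{BMM} divide the unipotent characters of $\Gb^F$ into \emph{$d$-Harish-Chandra series}. These are the unipotent $\ell$-blocks when $\ell$ is large and $q$ has order $d$ modulo $\ell$. The series of a $d$-cuspidal pair $(\Lb,\lambda)$ consists of characters $\rho_\psi$, where $\psi$ runs over the irreducible characters of the relative Weyl group $N$. Their degrees are governed by a cyclotomic Hecke algebra of $N$ \cite{BrM}.

Etingof and Ginzburg \cite{EG} attach to $W$, with equal parameters, an affine Poisson $\CM^\times$-variety $\ZC$, the \emph{Calogero--Moser space}. A primitive $d$-th root of unity, combined with $F$, acts on it by an automorphism $\tau$. For $\mathrm{GL}_n$, Bonnaf\'e and Maksimau \cite{BM} found that the components of $\ZC^\tau$ reproduce the $d$-Harish-Chandra series, including the parameters of the Hecke algebras. Bonnaf\'e \cite[\S12]{B2} conjectured that this persists for all $\Gb$. Below, $z_\rho$ is the $\CM^\times$-fixed point attached to a character $\rho$.

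\begin{quotation}
\noindent{\bf Conjecture U.} {\it Let $(\Lb,\lambda)$ be a unipotent $d$-cuspidal pair. Then $z_\lambda$ is a zero-dimensional leaf of the fixed locus for $\Lb$, and so labels a symplectic leaf of $\ZC^\tau$. The normalized closure of this leaf is the Calogero--Moser space of $N$, at the parameter of the cyclotomic Hecke algebra. The normalization map sends $z_\psi$ to $z_{\rho_\psi}$.}
\end{quotation}

In \cite{B2}, the existence of $z_\rho$ is assumed, as part of the Gordon--Martino conjecture. We construct it unconditionally. The evidence in \cite{B2} concerns type $A$, the Coxeter number in types $B_2$ and $G_2$, and classical groups with $d=1$ (see also \cite{BMS}). Our main result is the following.

\medskip
\noindent{\bf Theorem.} {\it Conjecture U holds for all $\Gb$ and all $d$, and the closures of these leaves cover $\ZC^\tau$.}
\medskip

In Section~\ref{sec:exc} we deduce that the zero-dimensional leaves of $\ZC$ correspond to Lusztig's cuspidal families, as predicted by Bellamy and Thiel \cite{BeT}. We then determine the leaves of all fixed loci in the exceptional types. One point is left undecided there: whether the character $\phi_{2100,20}$ of $E_8$ lies over the cuspidal point. Suzuki and Ree groups are not treated.

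The proof uses neither quiver varieties nor equations for $\ZC$. It starts from a criterion valid for all complex reflection groups (Theorem~\ref{theo:ell}): an elliptic class function which is an eigenvector of the Euler element comes from finite dimensional modules at cuspidal points. Pairing such a function with the eigenspaces of Gaudin operators gives measures supported on one leaf. Their limits recover Lusztig induction.

\medskip
\noindent{\it Commentary.} Several ingredients have earlier sources.
\begin{itemize}
\item The local models of $\ZC$ are due to Bezrukavnikov and Etingof \cite{BE}. The labelling of leaves is due to Bellamy \cite{Be1} and Losev, and to Bonnaf\'e \cite{B1} for $\ZC^\tau$.
\item Gaudin operators were brought into this subject in \cite{BR}. Their $\tau$-fixed eigenvalues appear in \cite{B3}.
\item Towers of parabolic subgroups come from Chapuy and Douvropoulos \cite{CD}. The invariance of tower functions under the Fourier transform, used in Proposition~\ref{prop:fam}, is Michel's \cite{Mi}.
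\item The graded traces of Section~\ref{sec:ell} are of the kind studied in \cite{KMP}. Ciubotaru \cite{Ci} obtained cuspidal points from one-$W$-type modules, a method which misses type $E_7$.
\end{itemize}

\section{Notation and main result}\label{sec:not}

\boite{{\bf Set-up.} {\it Let $W$ be a finite subgroup of $\mathrm{GL}(V)$. Let $\AC$ be a finite $W$-stable set of hyperplanes such that every $V^w$ is an intersection of members of $\AC$. For $H\in\AC$, let $\alpha_H$ be an equation of $H$ and $W_H$ its pointwise stabilizer. Fix a \emph{parameter}, that is, a $W$-equivariant family of elements $a_H\in\CM W_H$ with real eigenvalues. Let $\Gamma=\langle\tau\rangle$ be a finite cyclic group acting on $V$, normalizing $W$, and preserving $\AC$ and $a$. Fix a Hermitian form invariant under $W\rtimes\Gamma$.}}

Reflection groups with their reflecting hyperplanes satisfy this. The extra generality is needed for relative Weyl groups.

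\subsection{Calogero--Moser spaces}
Let $V_\reg$ be the complement of $\AC$, and $t,\kappa$ two indeterminates. Consider the algebra generated by $\CM[V_\reg]$, $W$ and commuting elements $y\in V$, with $[y,x]=t\langle y,x\rangle$ for $x\in V^*$. The \emph{rational Cherednik algebra} $\Hb_{t,\kappa}$ is its $\CM[t,\kappa]$-subalgebra generated by $\CM[V]$, $W$ and the Dunkl operators
$$D_y=y-\kappa\sum_{H\in\AC}\frac{\alpha_H(y)}{\alpha_H}\,a_H .$$
Adding scalars to the $a_H$ does not change it up to isomorphism. We recall the following from \cite{EG,Go,BR}.

The $D_y$ commute, and $\CM[V^*]$ will denote the polynomial algebra they generate. Multiplication identifies $\Hb_{t,\kappa}$ with $\CM[t,\kappa]\otimes\CM[V]\otimes\CM W\otimes\CM[V^*]$. The \emph{degree} is $1$ on $V^*$ and $-1$ on $V$. The \emph{order} is the filtration by the number of factors $y$.

Put $\Hb=\Hb_{0,1}\subset\CM[V_\reg\times V^*]\rtimes W$ and $\varepsilon=|W|^{-1}\sum w$. The centre $\Zb\simeq\varepsilon\Hb\varepsilon$ of $\Hb$ is a normal domain, finite over $\CM[V]^W\otimes\CM[V^*]^W$. It is a Poisson subalgebra of $\CM[V_\reg\times V^*]^W$ with the same fraction field, and its associated graded algebra is $\CM[V\times V^*]^W$. Write $\ZC=\ZC_a(V,W)=\operatorname{Spec}\Zb$. Its $\CM^\times$-fixed points form the fibre over $(0,0)\in V/W\times V^*/W$.

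For a $W$-module $E$, the Verma module $\Delta(E)=\CM[V]\otimes E$ is induced from $E$, with the $D_y$ acting on $E$ by zero. For $\chi\in\Irr W$, the degree $0$ part of $\Zb$ acts on $\Delta(\chi)$ by evaluation at a $\CM^\times$-fixed point $z_\chi$. The fibres of $\chi\mapsto z_\chi$ are the \emph{Calogero--Moser families}. The Euler element is $\eu=\sum x_iy_i$, for dual bases. It acts on the degree $i$ part of $\Delta(E)$ by $ti+\kappa\Omega$, where
$$\Omega=\sum_{H\in\AC}a_H .$$

The reduced fixed locus $\ZC^\tau$ is a Poisson variety, with bracket computed on $\tau$-invariant functions. It has finitely many leaves. Each closed irreducible Poisson subvariety is the closure of a leaf, which is its smooth locus \cite[\S2]{B1}. A point is \emph{$\tau$-cuspidal} if it is a leaf, and \emph{cuspidal} if this holds for $\tau=1$.

\subsection{Flats}
A \emph{flat} is an intersection of $V^\tau$ with members of $\AC$. For a flat $Y$, let $\AC_Y$ be the set of hyperplanes containing $Y$, let $\tilde Y$ be their intersection, and put $V_Y=\tilde Y^\perp$. Thus $Y=\tilde Y^\tau$. Let $U_Y$ be the complement in $V$ of the other hyperplanes, and $Y_\reg=Y\cap U_Y$. The Hermitian form embeds $Y^*$ and $\tilde Y^*$ in $V^*$.

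Let $W_Y$ be the pointwise stabilizer of $Y$. The datum $(V,W_Y,\AC_Y,a)$ gives $\Hb_Y$, $\Zb_Y$, $\Omega_Y$ and
$$\ZC_Y=\ZC_a(V_Y,W_Y)\times\tilde Y\times\tilde Y^*.$$

\subsection{Unipotent characters}\label{sub:unip}
Let $(\Lb,\lambda)$ be a unipotent $d$-cuspidal pair of $\Gb$, and $\Tb\subset\Lb$ an $F$-stable maximal torus. Let $V$ be the complexified cocharacter lattice of $\Tb$, on which $F$ acts as $q\phi$. We take for $\AC$ the reflecting hyperplanes of the Weyl group $W$, for $a_H$ the reflection in $H$, and $\tau=\zeta^{-1}\phi$ with $\zeta$ a primitive $d$-th root of unity. The variety $\ZC^\tau$ does not depend on $\Tb$.

Flats $X$ correspond to $d$-split Levi subgroups $\Mb_X\supset\Tb$, with Weyl group $W_X$. Define $Y$ by $\Lb=\Mb_Y$. The group $N=N_{\Gb^F}(\Lb,\lambda)/\Lb^F$ acts faithfully on $Y$. With $\AC'=\{H\cap Y\mid H\notin\AC_Y\}$, the triple $(Y,N,\AC')$ satisfies the set-up. Its flats are the flats $X\subset Y$, and $N_X$ is the relative Weyl group of $(\Lb,\lambda)$ in $\Mb_X$.

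We use the following form of \cite[Theorem~3.2]{BMM}. The $d$-Harish-Chandra series, indexed by the conjugacy classes of $d$-cuspidal pairs, partition the unipotent characters. For $X\subset Y$ there is an isometry $I_X$ from $\mathbb Z\Irr N_X$ onto the lattice spanned by the series of $(\Lb,\lambda)$ in $\Mb_X$. These isometries are compatible with conjugation, $I_Y(1)=\lambda$, and they turn induction into Lusztig induction. We fix them, write $I$ for that of $\Gb$, and put $I_X(\psi)=\pm\rho_\psi$.

A unipotent character $\rho$ belongs to a $\phi$-stable Lusztig family $\FC\subset\Irr W$. The element $\Omega$ acts on all members of $\FC$ by the same scalar
$$\Omega(\rho)=|\AC|-\operatorname{val}(\rho)-\deg(\rho),$$
where $\operatorname{val}$ and $\deg$ refer to the degree polynomial of $\rho$ \cite{Lu,GM}. Proposition~\ref{prop:fam} will show that $z_\chi$ is constant on $\FC$. We call this point $z_\rho$.

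For $K\in\AC'$, the group $N_K$ is cyclic. Define a parameter $a'$ for $(Y,N,\AC')$ by
\begin{equation}\label{eq:par}
\theta(a'_K)=\Omega(\rho_\theta)-\Omega(\lambda)\qquad(\theta\in\Irr N_K),
\end{equation}
the two terms being computed in $\Mb_K$ and in $\Lb$.

\begin{rema}
This is the parameter of the cyclotomic Hecke algebra of \cite{BrM}. Indeed, put $e=|N_K|$. The Hecke generator at $K$ has eigenvalues $u_\theta$, each a root of unity times some $q^{m_\theta}$. The degree of $\rho_\theta$ is inversely proportional to the Schur element $\prod_{\theta'\ne\theta}(1-u_\theta/u_{\theta'})$. The valuation and degree of this product add up to $em_\theta-\sum m_{\theta'}$. Hence $\theta(a'_K)=em_\theta+\text{constant}$, which is the usual dictionary between Hecke and Cherednik parameters.\finl
\end{rema}

\begin{theo}\label{theo:main}
Let $(\Lb,\lambda)$ be a unipotent $d$-cuspidal pair.
\begin{itemize}
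\item[(a)] The point $z_\lambda\in\ZC_a(V_Y,W_Y)$ is $\tau$-cuspidal. Its stabilizer in $N_{\Gb^F}(\Lb)/\Lb^F$ is $N$.
\item[(b)] There are a leaf $\SC_{\Lb,\lambda}$ of $\ZC^\tau$ and a $\CM^\times$-equivariant Poisson morphism
$$j:\ZC_{a'}(Y,N)\longrightarrow\ZC^\tau$$
which is the normalization of $\overline\SC_{\Lb,\lambda}$.
\item[(c)] $j(z_\psi)=z_{\rho_\psi}$ for all $\psi\in\Irr N$.
\item[(d)] $\ZC^\tau$ is the union of the $\overline\SC_{\Lb,\lambda}$. Its connected components correspond to the classes of unipotent characters for the equivalence relation generated by lying in the same series and having the same point $z_\rho$.
\end{itemize}
\end{theo}

The formulation in \cite{B2} lets the leaf be governed by the whole group $N_{\Gb^F}(\Lb)/\Lb^F$, and asks that $a'$ be obtained by restriction. When this group differs from $N$, the theorem shows that the right group is $N$.

\section{Preliminaries on elliptic class functions}\label{sec:ell}

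We return to the general set-up. Let $\CC(W\tau)$ be the space of $W$-invariant functions on the coset $W\tau\subset W\rtimes\Gamma$, with $\langle f,g\rangle=|W|^{-1}\sum f\bar g$. Extensions of the $\tau$-stable $\chi\in\Irr W$ form an orthonormal basis. Grouping them according to $z_\chi$ gives an orthogonal decomposition $f=\sum_pf_p$. The operator $(\Omega f)(w)=f(\Omega w)$ is self-adjoint, and multiplies $f_p$ by $\eu(p)$. We call $f$ \emph{elliptic} if $f(w)=0$ whenever $V^w\ne0$. We write $\mathfrak m_p\subset\Zb$ for the ideal of $p$.

\begin{theo}\label{theo:ell}
Let $f\in\CC(W\tau)$ be an elliptic eigenvector of $\Omega$, and suppose $f_p\neq0$. Then $f_p$ is elliptic and $p$ is $\tau$-cuspidal. Moreover
$$f_p(w)=\det(1-w\mid V^*)\,\ell(w)\qquad(w\in W\tau),$$
where $\ell$ is a linear combination of characters of finite dimensional $\Hb\rtimes\Gamma$-modules killed by $\mathfrak m_p$.
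\end{theo}

\begin{proof}
For a $W\rtimes\Gamma$-module $E$ and $h\in\Hb_{t,\kappa}$ of degree $0$, put
$$T_E(h)=\sum_{i\ge0}\qb^i\Tr(h\tau\mid\Delta(E)_i).$$
Put $T_E(h)=0$ in other degrees. This depends linearly on the character of $E$ on $W\tau$, so it defines $T=T_f$. Let $c$ be the eigenvalue of $f$. For $h$ of degree $m$ and $w\in W$,
\begin{equation}\label{eq:trace}
T(hh')=\qb^mT(h'\,\tau(h)),\qquad
T(\eu^kw)=(t\qb\partial_\qb+\kappa c)^k\frac{f(w\tau)}{\det(1-\qb w\tau\mid V^*)}.
\end{equation}
Let $u$ be a generator $x$ or $D_y$ which is an eigenvector of $w\tau$, with eigenvalue $\omega$. The first relation gives
\begin{equation}\label{eq:red}
(1-\omega\qb^{\pm1})\,T(buw)=T([b,u]w).
\end{equation}
By induction on the total number of generators $x$ and $D_y$, the values of $T$ lie in $\CM(\qb)[t,\kappa]$.

\fact{1}{The values of $T$ have no pole at $\qb=1$.}

The map $T$ is homogeneous when $t$, $\kappa$ and the $D_y$ are given weight $1$, so we may put $t=1$. Let $\mathcal O$ be the local ring at $\qb=1$, and suppose that $T$ is non-zero modulo $\mathcal O[\kappa]$. Take the lowest power of $\kappa$ occurring in any value. Its coefficient is a non-zero map $\bar T:\Hb_{1,0}\to\CM(\qb)/\mathcal O$, which satisfies the first relation of \eqref{eq:trace}. Here $\Hb_{1,0}$ is the semidirect product of the Weyl algebra with $W$. As $f$ is elliptic, $\bar T(\eu^kw)=0$ for all $k$ and $w$.

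Fix $w$. Suppose $b\mapsto\bar T(bw)$ vanishes on the elements of total degree $<m$ of the Weyl algebra. It then defines a linear map on the homogeneous polynomials of degree $m$ on $V\oplus V^*$. If $\omega\ne1$, then $1-\omega\qb^{\pm1}$ is a unit of $\mathcal O$. So by \eqref{eq:red} this map factors through restriction to $V^{w\tau}\oplus V^{*w\tau}$.

If $x$ and $y$ are fixed by $w\tau$, then $\bar T([xy,b]w)=0$. The map is therefore invariant under $\mathfrak{gl}(V^{w\tau})$, and is determined by its values on invariant polynomials. These are spanned by the restricted symbols of the $\eu^k$, on which it vanishes. By induction $\bar T=0$, a contradiction. This proves Fact~1.

Now put $\kappa=1$. Choose $z\in\Zb$ of degree $0$, equal to $1$ at $p$ and to $0$ at the other $\CM^\times$-fixed points. At $t=0$ we have $T_f(zw)=f_p(w\tau)/\det(1-\qb w\tau\mid V^*)$. By Fact~1, $f_p$ is elliptic. We may thus assume $f=f_p$.

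At $t=0$ we then have $T(zh)=z(p)T(h)$ for all $z\in\Zb$. This is clear if $z$ has degree $0$. If $z$ is a $\tau$-eigenvector of non-zero degree, \eqref{eq:trace} forces $T(zh)=0$. Let $T_0$ be the specialization of $T$ at $t=0$ and $\qb=1$. It kills $\mathfrak m_p\Hb$, and
$$f(w\tau)=\det(1-w\tau\mid V^*)\,T_0(w).$$
The map $h\tau\mapsto T_0(h)$, extended by zero on the other powers of $\tau$, is a trace on the finite dimensional algebra $(\Hb/\mathfrak m_p\Hb)\rtimes\Gamma$. On idempotents, a trace depends only on the class of the corresponding projective module. So it agrees on all idempotents, and hence on $W\rtimes\Gamma$, with a combination $\ell$ of simple characters.

Finally, let $z_1,z_2\in\Zb$ be $\tau$-invariant. Lift them to $W\rtimes\Gamma$-invariant elements $\tilde z_i\in\Hb_{t,1}$. At $\qb=1$ we have $T([\tilde z_1,\tilde z_2]w)=0$. Dividing by $t$ and putting $t=0$ gives $\{z_1,z_2\}(p)\,T_0(w)=0$. Since some $T_0(w)$ is non-zero, $p$ is $\tau$-cuspidal.
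\end{proof}

\begin{lem}\label{lem:orth}
Let $f=f_p$ be elliptic. Let $\MC$ be an $\Hb\rtimes\Gamma$-module, flat over $\CM[V]$, with $E=\MC/V^*\MC$ finite dimensional. If an element of $\mathfrak m_p$ acts bijectively on $\MC$, then $\langle\ch E,f\rangle=0$.
\end{lem}

\begin{proof}
Put $B=\CM[V]\rtimes W$. The Koszul resolution of $\MC$ over $\CM[V^*]$ has terms $\Hb\otimes_B(\Lambda^iV\otimes\MC)$, which are flat over $\Hb$. Its differential is $\Hb$-linear. Indeed, $[D_y,x]$ is a combination of terms $\alpha_s(y)s$, with $s$ a reflection, and $s$ fixes the image of the contraction by $\alpha_s$ in $\Lambda V$.

Let $L$ be a finite dimensional $\Hb\rtimes\Gamma$-module killed by $\mathfrak m_p$. Then $\operatorname{Tor}^\Hb_\bullet(L^*,\MC)=0$. Since $V^*$ acts nilpotently on $L$, flatness shows that $\tau$ has the same trace on $L^*\otimes_B(\Lambda^iV\otimes\MC)$ as on $(L^*\otimes\Lambda^iV\otimes E)^W$. The alternating sum gives
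$$\sum_{w\in W\tau}\overline{\ch L(w)}\,\det(1-w\mid V)\ch E(w)=0 .$$
We conclude by Theorem~\ref{theo:ell}.
\end{proof}

\section{Preliminaries on Gaudin operators}\label{sec:gau}

\subsection{Local models}
For a flat $Y$, the symbol $[U_Y]$ denotes localization over $U_Y$. The next lemma is a form of the Bezrukavnikov--Etingof isomorphism.

\begin{lem}\label{lem:BE}
If an $\Hb$-module $\MC$ is free over $\CM[V]$, then $\MC[U_Y]$ is an $\Hb_Y$-submodule of $\MC[V_\reg]$. Inside $\CM[V_\reg\times V^*]$, multiplication gives
$$\Zb\otimes_{\CM[V]^W}\CM[U_Y]^{W_Y}\simeq\Zb_Y[U_Y].$$
\end{lem}

\begin{proof}
The Dunkl operators of $\Hb_Y$ are $D_y+\sum_{H\notin\AC_Y}\alpha_H(y)\alpha_H^{-1}a_H$. They map $\MC$ into $\MC[U_Y]$, and their commutators with $\CM[U_Y]$ lie in $\CM[U_Y]\rtimes W_Y$. This proves the first claim.

Apply it to $\PC=\Hb\cdot1\subset\CM[V_\reg\times V^*]$, which is isomorphic to $\Hb\varepsilon$. We get $\PC_Y[U_Y]\subset\PC[U_Y]$. Equality holds, as both sides have associated graded module $\CM[U_Y\times V^*]$. Hence $\Zb=\PC^W\subset\Zb_Y[U_Y]$. The stabilizers of points of $U_Y$ lie in $W_Y$. So $U_Y/W_Y\to V/W$ is \'etale, and $(U_Y\times V^*)/W_Y$ is the pull-back of $(V\times V^*)/W$. The map of the lemma is thus an isomorphism on associated graded algebras.
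\end{proof}

\subsection{Measures}

\boite{{\bf Hypothesis.} {\it Until the end of Section~\ref{sec:leaf}, we fix a flat $Y$, put $P=W_Y$, and fix a non-zero $f\in\CC(P\tau)$ which is elliptic on $V_Y$. We assume that $f=f_p$ for a point $p\in\ZC_a(V_Y,P)$, and write $\Omega_Yf=cf$.}}

By Lemma~\ref{lem:BE}, the points $(p,v,\xi)$ of $\ZC_Y$ define a $\CM^\times$-equivariant morphism
$$\iota:Y_\reg\times Y^*\longrightarrow\ZC^\tau .$$
It is Poisson, because $p$ is $\tau$-cuspidal. If $h\in\CM[V^*]^W$ is homogeneous of order $m$, comparing symbols gives
\begin{equation}\label{eq:symb}
h(\iota(v,\xi))=h(\xi)+(\text{terms of degree}<m\text{ in }\xi).
\end{equation}

Let $X$ be a flat, $E$ a $W_X\rtimes\Gamma$-module and $u\in X^*$. Let $\Delta(u,E)$ be the module induced from $\CM[V^*]\rtimes W_X$, with $D_y$ acting on $E$ by $\langle y,u\rangle$. Its fibre at $v\in Y_\reg$ is $J=\Ind_{W_X}^WE$. By Lemma~\ref{lem:BE}, $P\rtimes\Gamma$ and $\Zb_Y[U_Y]$ act on $J$. The elements $y\in\tilde Y\subset\Zb_Y$ act by the commuting \emph{Gaudin operators}
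$$G_y(v,u)=y_u+\sum_{H\notin\AC_Y}\frac{\alpha_H(y)}{\alpha_H(v)}\,a_H ,$$
where $y_u$ is the scalar $\langle y,wu\rangle$ on $w\otimes E$. Let $J_\xi$, for $\xi\in\tilde Y^*$, be their generalized eigenspaces. Define a complex measure on $Y^*$ by
$$\mu_{v,u}(E)=\sum_{\xi\in Y^*}\langle\ch J_\xi,f\rangle\,\delta_\xi .$$
Eigenspaces which are not $\tau$-stable do not contribute to traces on $P\tau$. So, for $\varphi\in\CM[Y^*]$,
\begin{equation}\label{eq:mom}
\int\varphi\,d\mu_{v,u}(E)=\big\langle w\mapsto\Tr(\varphi(G)\,w\mid J),\ f\big\rangle .
\end{equation}
Thus $\mu_{v,u}$ extends linearly to $g\in\CC(W_X\tau)$, and its moments are polynomial in $u$. At $u=0$ it depends only on $\Ind g\in\CC(W\tau)$, and we write it $\mu_v(\Ind g)$.

\begin{lem}\label{lem:supp}
\begin{itemize}
\item[(a)] If $\xi$ is in the support of $\mu_{v,u}(g)$, then $h(\iota(v,\xi))=h(u)$ for all $h\in\CM[V^*]^W$.
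\item[(b)] If $z\in\Zb$ has degree $0$ and $g\in\CC(W\tau)$, then $\mu_v(\sum_oz(o)g_o)=z(\iota(v,\cdot))\,\mu_v(g)$, where $o$ runs over the $\CM^\times$-fixed points.
\item[(c)] If $\dim X>\dim Y$ and $g\in\CC(W_X\tau)$, then $\mu_v(\Ind g)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Restrict $\Delta(u,E)[U_Y]$ to the slice $v+V_Y$, and complete at $v$. The result is an $\Hb_Y\rtimes\Gamma$-module, free of finite rank over $\CM[[V_Y]]$, with fibre $J$. It decomposes according to the points $(p',v,\xi)$ of $\ZC_Y$. If $p'\neq p$, an element of $\mathfrak m_p$ acts bijectively on the corresponding summand. If that summand is $\tau$-stable, its fibre is orthogonal to $f$ by Lemma~\ref{lem:orth}.

Hence $\langle\ch J_\xi,f\rangle\ne0$ implies that $\iota(v,\xi)$ lies in the support of $\Delta(u,E)$. This gives (a), as $h$ acts on this module by $h(u)$. It gives (b), as $z$ acts on $\Delta(\chi)$ by $z(z_\chi)$.

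For fixed $v$, the image of $\iota(v,\cdot)$ in $V^*/W$ has dimension at most $\dim Y$. Under the hypothesis of (c), it misses the image of a general $u\in X^*$. Then $\mu_{v,u}(g)=0$ by (a). The moments being polynomial in $u$, this holds at $u=0$.
\end{proof}

\subsection{Towers}
Let $Y=X_0\supsetneq X_1\supsetneq\dots\supsetneq X_m$ be a chain of flats ending at the smallest flat, with $m\ge0$. For exponents $k_1,\dots,k_m$, define the \emph{tower operator}
$$A=(\Omega_{X_m}-c)^{k_m}\Ind\cdots(\Omega_{X_1}-c)^{k_1}\Ind:\ \CC(P\tau)\longrightarrow\CC(W\tau),$$
the inductions being along the groups $W_{X_i}$. Frobenius reciprocity gives
\begin{equation}\label{eq:adj}
\langle g,Af\rangle=\Big\langle w\mapsto g\Big(\prod_i(\Omega_{X_i}-\Omega_Y)^{k_i}\,w\Big),\ f\Big\rangle .
\end{equation}

\begin{lem}\label{lem:tower}
There are points $v(\eta)\in Y_\reg$ and polynomials $\varphi_\eta$ on $Y^*$ such that
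$$\langle g,Af\rangle=\lim_{\eta\to0}\int\varphi_\eta\,d\mu_{v(\eta)}(g)\qquad\text{for all }g\in\CC(W\tau).$$
They depend only on the chain, the exponents, and the arrangement induced on $Y$.
\end{lem}

\begin{proof}
Choose $v_i\in(X_i)_\reg$. Put $y_k=\sum_{i<k}\eta^{m-i}v_i$ and $v(\eta)=y_m$. Suppose $H$ contains $X_{i+1}$ but not $X_i$. Then $\alpha_H(y_k)/\alpha_H(v(\eta))$ equals $1$ if $k>i$, and tends to $0$ otherwise. Hence $G_{y_k}(v(\eta),0)$ tends to $\Omega_{X_k}-\Omega_Y$. Take $\varphi_\eta=\prod_iy_i^{k_i}$, and compare \eqref{eq:mom} with \eqref{eq:adj}.
\end{proof}

\begin{coro}\label{coro:van}
Let $X$ be a flat with $\dim X>\dim Y$, and $g\in\CC(W_X\tau)$. Then $\langle(\Ind g)_o,Af\rangle=0$ for every $\CM^\times$-fixed point $o$ and every tower operator $A$.
\end{coro}

\begin{proof}
Combine Lemma~\ref{lem:supp}(b), (c) with Lemma~\ref{lem:tower}.
\end{proof}

By Theorem~\ref{theo:ell} and linearity, the corollary holds for every elliptic eigenvector $f$ of $\Omega_Y$.

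Now let $\tau=1$, and let the flat and the function vary. Denote by $\TC(W)$ the span of the functions $A1$, for towers starting at the flat $V$. Denote by $\DC(W)$ the span of the $Af$, for towers starting at a flat $Y\neq V$ and elliptic eigenvectors $f$ of $\Omega_Y$. Write $\reg=\sum\chi(1)\chi$.

\begin{lem}\label{lem:span}
We have $\CC(W)=\TC(W)+\DC(W)$. Each component $\reg_o$ is orthogonal to $\DC(W)$.
\end{lem}

\begin{proof}
The second claim is Corollary~\ref{coro:van} with $X=V$. For the first, argue by induction on $|\AC|$. The orthogonal complement of $\TC(W)+\DC(W)$ is $\Omega$-stable. By induction, it is orthogonal to all functions induced from $W_X$, for $X$ other than the smallest flat $X_{\min}$. So it is spanned by eigenvectors which are elliptic on $V_{X_{\min}}$. These belong to $\TC(W)+\DC(W)$, by taking $m=0$. The complement is therefore zero.
\end{proof}

\section{Closures of leaves}\label{sec:leaf}

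We return to arbitrary $\tau$ and the fixed pair $(Y,f)$. Let $\bar N$ be the quotient by $P$ of the stabilizer of $Y$ in $W$. It normalizes $P\tau$ and acts on $\ZC_a(V_Y,P)$. Let $N$ be the stabilizer of $p$ in $\bar N$, and $\AC'$ the arrangement induced on $Y$.

\begin{prop}\label{prop:leaf}
Assume that $f$ is $N$-invariant. Let $a'$ be a parameter for $(Y,N,\AC')$ such that, for all $K\in\AC'$ and $k\ge0$,
\begin{equation}\label{eq:hyp}
\big\langle(\Omega_K-c)^k\Ind_P^{W_K}f,\ \Ind_P^{W_K}f\big\rangle=\|f\|^2\sum_{\theta\in\Irr N_K}\theta(a'_K)^k .
\end{equation}
Let $\Zb'\subset\CM[Y_\reg\times Y^*]^N$ be the algebra of $\ZC_{a'}(Y,N)$. Let $\mu'$ denote the measures of this datum, for $\tau=1$, the flat $Y$ and the function $1$. Then:
\begin{itemize}
\item[(a)] $\iota^*\Zb\subset\Zb'$, and the resulting morphism $j:\ZC_{a'}(Y,N)\to\ZC^\tau$ is the normalization of the closure of a leaf;
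\item[(b)] $\mu_v(\Ind_P^Wf)=\|f\|^2\mu'_v(\reg)$ for all $v\in Y_\reg$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $v\in Y_\reg$. Call $u_0\in Y^*$ \emph{general} if its stabilizer in $W$ is $P$, if $Wu_0\cap Y^*=\bar Nu_0$, and if $Y^*\to V^*/W$ is an immersion at $u_0$. Put $u=Ru_0$ with $R$ large, and consider the equations
$$h(\iota(v,\xi))=h(u)\qquad(h\in\CM[V^*]^W).\leqno(*)$$

\fact{1}{For $n\in\bar N$, there is at most one solution $\xi_n$ of $(*)$ with $\xi_n/R$ close to $nu_0$. It exists for $n\in N$, and $\mu_{v,u}(f)=\|f\|^2\sum_{n\in N}\delta_{\xi_n}$.}

By \eqref{eq:symb}, the rescaled equations for $\xi/R$ are polynomial in $1/R$, and become $h(\xi/R)=h(u_0)$ at $1/R=0$. Uniqueness follows from the immersion property. The operators $G_y(v,u)/R$ tend to $y_{u_0}$, so $\xi/R$ stays bounded on the support of $\mu_{v,u}(f)$. By Lemma~\ref{lem:supp}(a), it is then close to some $nu_0$ with $n\in\bar N$.

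For a $P\rtimes\Gamma$-module $E$, consider the sum of the $J_\xi$ with $\xi/R$ close to $nu_0$. By continuity, it has the same character as the $nu_0$-eigenspace of the operators $y_{u_0}$. If $wu_0$ restricts to $nu_0$ on $\tilde Y$, comparing norms gives $wu_0=nu_0$. So this eigenspace is $n\otimes E$. The mass of $\mu_{v,u}(f)$ near $nu$ is therefore $\langle{}^nf,f\rangle$. This equals $\|f\|^2$ if $n\in N$, and $0$ otherwise, since ${}^nf$ belongs to the point $np$. Fact~1 follows.

Let $\Bb$ be the integral closure of $\CM[Y]\cdot\iota^*\Zb$ in $\CM(Y\times Y^*)$. It is also that of $\CM[Y]\cdot\iota^*\CM[V^*]^W$. For $K\in\AC'$, put $Q_K(E)=\prod_\theta(E-\theta(a'_K))$.

\fact{2}{Suppose $\AC'=\{K\}$, and put $e=|N|$. Let $x,\xi$ be dual coordinates on the line $K^\perp\cap Y$ and on its dual. Then $\Bb$ is the integral closure of the algebra generated by $\CM[Y]$, $\CM[K^*]$ and $x^{-e}Q_K(x\xi)$.}

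Splitting off the factor $\tilde K\times\tilde K^*$, we may assume $K=0$. Then $N$ is the group of $e$-th roots of unity. Take $x(v)=1$. By Fact~1, the power sums of the $\xi_n$ are moments of $\|f\|^{-2}\mu_{v,u}(f)$. Hence the coefficients of $Q_u(E)=\prod_{n\in N}(E-\xi_n)$ are polynomials in $u$. They are $N$-invariant, because $(*)$ is unchanged when $u$ is replaced by $nu$. Since $\xi_n\sim nu$, we get $Q_u=Q_0-u^e$.

Now $G_v(v,0)=\Omega_K-\Omega_Y$. So the power sums of the roots of $Q_0$ are given by \eqref{eq:hyp}, and $Q_0=Q_K$. Thus $Q_K(\xi_n)=u^e$.

Let $h\in\CM[V^*]^W$ be homogeneous of order $m$. Its restriction to $Y^*$ is $\beta u^m$, with $\beta=0$ unless $e$ divides $m$. By $(*)$, we have $h(\iota(v,\xi))=\beta Q_K(\xi)^{m/e}$ for infinitely many $\xi$. By homogeneity,
\begin{equation}\label{eq:rk1}
\iota^*h=\beta\,\big(x^{-e}Q_K(x\xi)\big)^{m/e}.
\end{equation}
Some $h$ with $m>0$ has $\beta\ne0$. This proves Fact~2.

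\fact{3}{In general, $\Bb$ depends only on $Y$, $\AC'$ and the polynomials $Q_K$.}

Put $r=\dim Y$. By \eqref{eq:symb}, $\Bb$ is a finitely generated normal domain of dimension $2r$, and its localization over $Y_\reg$ is $\CM[Y_\reg\times Y^*]$. The algebra $\iota^*\CM[V^*]^W$ is Poisson commutative, so its transcendence degree is at most $r$. The fibres of $\operatorname{Spec}\Bb\to Y$ thus have dimension at most $r$. Consequently every prime divisor either meets the preimage of $Y_\reg$ or dominates some $K\in\AC'$.

By normality, $\Bb$ is the intersection of $\CM[Y_\reg\times Y^*]$ and of the localizations of $\Bb$ at the generic points of the $K$. By Lemma~\ref{lem:BE}, the localization at $K$ is unchanged when $W$ is replaced by $W_K$. Fact~2 describes it, which proves Fact~3.

We now prove (a). Fact~3 also applies to the datum $(Y,N,\AC',a')$, with the function $1$ and the same polynomials $Q_K$. So $\Bb$ is the integral closure of $\CM[Y]\cdot\Zb'$. As $\Zb'$ is normal, $\Bb^N=\Zb'$. Since $\iota$ is $N$-invariant, $\iota^*\Zb\subset\Zb'$, and this extension is finite.

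Suppose $\iota(v,\xi)=\iota(v',\xi')$ with $v$ general. Then $v'=nv$ for some $n\in\bar N$. The points $(np,nv,n\xi)$ and $(p,v',\xi')$ have the same images in $\ZC$ and in $U_Y/P$, so they coincide by Lemma~\ref{lem:BE}. Hence $n\in N$ and $\xi'=n\xi$. Thus $j$ is finite and birational onto its image. It is Poisson, so this image is the closure of a leaf.

For (b), let $h\in\CM[V^*]^W$ be homogeneous of order $m$, and view $h|_{Y^*}$ as an element of $\Zb'$. By \eqref{eq:symb}, the element $\iota^*h-h|_{Y^*}$ has degree $-m$ and order $<m$, so it is zero. Therefore the points given by Fact~1 for $\mu'_{v,u}(1)$ solve $(*)$. By uniqueness they are the $\xi_n$. So $\mu_{v,u}(f)=\|f\|^2\mu'_{v,u}(1)$ for large $R$. The moments being polynomial in $R$, this holds at $u=0$.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

\boite{{\bf Hypothesis.} {\it In this section we use the notation of \S\ref{sub:unip}.}}

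We use the following standard facts \cite{Lu,GM}. The map
$$g\longmapsto|W|^{-1}\sum_{w\in W}g(w\tau)R_{\Tb_w}^\Gb(1)$$
identifies $\CC(W\tau)$ isometrically with the uniform unipotent class functions. It turns induction into Lusztig induction. The orthogonal projection $\gamma\mapsto\gamma^\un$ onto this space commutes with Lusztig induction and restriction, and respects Lusztig families. It is non-zero on each unipotent character. We extend $\Omega$ to unipotent class functions by $\Omega\rho=\Omega(\rho)\rho$.

Suppose $\gamma$ is killed by Lusztig restriction to all proper $d$-split Levi subgroups of $\Mb_X$. Then $\gamma^\un$ is elliptic on $V_X$. Indeed, $\gamma^\un(w\tau)=\langle\gamma,R_{\Tb_w}(1)\rangle$, and $\Tb_w$ lies in such a subgroup whenever $V_X^{w\tau}\ne0$.

\subsection{The point attached to a family}

\begin{prop}\label{prop:fam}
Each Lusztig family of $W$ is contained in a Calogero--Moser family.
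\end{prop}

\begin{proof}
We may take $\Gb$ split and $\tau=1$. Let $\rho_\psi$, for $\psi\in\Irr W$, be the principal series characters, and let $R_\chi$ be the almost characters. Define an endomorphism of $\CC(W)$ by $\Phi(\chi)=\sum_\psi\langle R_\chi,\rho_\psi\rangle\psi$. Both $\chi\mapsto R_\chi$ and $\psi\mapsto\rho_\psi$ commute with parabolic induction and restriction, and respect families. So $\Phi$ commutes with induction, restriction and $\Omega$.

It follows that $\Phi$ fixes $\TC(W)$ pointwise and preserves $\DC(W)$. By Lemma~\ref{lem:span}, the image of $\Phi-1$ lies in $\DC(W)$, and $\langle\reg_o,\Phi\chi\rangle=\langle\reg_o,\chi\rangle$ for each fixed point $o$.

Take for $\chi$ the special character of a family $\FC$. For $\psi\in\FC$, the number $\langle R_\chi,\rho_\psi\rangle$ is the lowest coefficient of the generic degree of $\psi$, which is positive \cite[Chapter~4]{Lu}. If some $\psi\in\FC$ has $z_\psi=o$, then $\langle\reg_o,\Phi\chi\rangle>0$. Hence $z_\chi=o$.
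\end{proof}

\subsection{Proof of (a) and (b)}
Put $f=\lambda^\un\in\CC(W_Y\tau)$, $p=z_\lambda$ and $c=\Omega(\lambda)$. Then $f=f_p$ is non-zero and elliptic. By Theorem~\ref{theo:ell}, $p$ is $\tau$-cuspidal. The group $\bar N$ of Section~\ref{sec:leaf} is $N_{\Gb^F}(\Lb)/\Lb^F$. The next lemma completes the proof of (a).

\begin{lem}\label{lem:stab}
If $n\in\bar N$ fixes $z_\lambda$, then it fixes $\lambda$.
\end{lem}

\begin{proof}
We may assume $\Gb$ adjoint. For the components of $\Lb$ of type $A$, a unipotent character is determined by its point, since Calogero--Moser families are singletons \cite{Go}.

Each simple factor of $\Gb$ contains at most one component of $\Lb$ of another type. So $n$ preserves each such component, and acts on it by an algebraic automorphism compatible with $F$. Such an automorphism fixes all unipotent characters, except for some characters in type $D$ which are alone in their Lusztig family \cite[Theorem~4.5.11]{GM}. In type $D$, Calogero--Moser and Lusztig families coincide \cite{BeT}. These characters too are therefore determined by their point.
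\end{proof}

\begin{lem}\label{lem:norm}
Let $B$ be a linear combination of composites of Lusztig inductions, along chains of $d$-split Levi subgroups from $\Lb$ to $\Gb$, and of operators which are scalar on each family. If $\gamma$ is in the span of the series of $(\Lb,\lambda)$, then
$$\langle Bf,\gamma\rangle=\|f\|^2\langle B\lambda,\gamma\rangle .$$
\end{lem}

\begin{proof}
Write $f=\sum_\nu\langle f,\nu\rangle\nu$, with $\nu$ in the family of $\lambda$. By the theorem of Brou\'e, Malle and Michel, $B\nu$ is orthogonal to $\gamma$ unless $\nu$ is $d$-cuspidal and $\bar N$-conjugate to $\lambda$. In that case $\nu=\lambda$, by Lemma~\ref{lem:stab}. Finally, $\langle f,\lambda\rangle=\|f\|^2$.
\end{proof}

Apply this lemma in $\Mb_K$, with $B=(\Omega-c)^kR_\Lb^{\Mb_K}$ and $\gamma=R_\Lb^{\Mb_K}\lambda=\sum_\theta\pm\rho_\theta$. Since $Bf$ is uniform, $\gamma$ may be replaced by $\gamma^\un=\Ind f$ on the left-hand side. This gives \eqref{eq:hyp} for the parameter \eqref{eq:par}. Proposition~\ref{prop:leaf} now proves (b).

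\subsection{Proof of (c)}
Primes refer to the datum $(Y,N,\AC',a')$.

\begin{lem}\label{lem:euler}
For each flat $X\subset Y$, we have $I_X\circ\Omega'_X=(\Omega-c)\circ I_X$.
\end{lem}

\begin{proof}
We may assume $\Mb_X=\Gb$. Put
$$B=(\Omega-c)R_\Lb^\Gb-\sum_{K\in\AC'}R_{\Mb_K}^\Gb(\Omega-c)R_\Lb^{\Mb_K}.$$
Each $H\notin\AC_Y$ contains exactly one $K$, so $\Omega-\Omega_Y=\sum_K(\Omega_K-\Omega_Y)$. By \eqref{eq:adj}, $Bf=0$. Lemma~\ref{lem:norm} with $\gamma=B\lambda$ gives $B\lambda=0$.

On the other hand, $\Omega'\reg=\sum_K\Ind_{N_K}^N(a'_K\reg)$. Hence, by \eqref{eq:par},
$$B\lambda=(\Omega-c)I(\reg)-I(\Omega'\reg)=\sum_\psi\psi(1)\big(\Omega(\rho_\psi)-c-\Omega'(\psi)\big)I(\psi),$$
where $\Omega'(\psi)$ is the eigenvalue of $\Omega'$ on $\psi$. So every coefficient vanishes.
\end{proof}

Thus $I$ carries each tower operator $A'$ of $N$ to the tower operator $A$ with the same chain and exponents.

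Fix a $\CM^\times$-fixed point $o$ of $\ZC$, and put
$$\Theta_1=\sum_{j(z_\psi)=o}\psi(1)\psi,\qquad\Theta_2=\sum_{z_{\rho_\psi}=o}\psi(1)\psi,\qquad g=(\Ind_{W_Y}^Wf)_o .$$
We must show that $\Theta_1=\Theta_2$. Let $\pi$ be the projection onto the span of the $\rho$ with $z_\rho=o$. By Proposition~\ref{prop:fam}, $g=\pi R_\Lb^\Gb f$. Also $I(\Theta_2)=\pi R_\Lb^\Gb\lambda$. Lemma~\ref{lem:norm} gives
\begin{equation}\label{eq:theta}
\langle g,I(\beta)^\un\rangle=\|f\|^2\langle\Theta_2,\beta\rangle\qquad(\beta\in\CC(N)).
\end{equation}
By Lemma~\ref{lem:span}, it suffices to compare $\langle\Theta_1,\beta\rangle$ with $\langle\Theta_2,\beta\rangle$ in two cases.

\medskip
\noindent{\bf First case: $\beta=A'1\in\TC(N)$.} Then $I(\beta)^\un=Af$. Choose $z\in\Zb$ of degree $0$, equal to $1$ at $o$ and to $0$ at the other fixed points. Lemma~\ref{lem:supp}(b), applied to $W$ and to $N$, and Proposition~\ref{prop:leaf}(b) give
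$$\mu_v(g)=(j^*z)\,\mu_v(\Ind f)=\|f\|^2(j^*z)\,\mu'_v(\reg)=\|f\|^2\mu'_v(\Theta_1).$$
Apply Lemma~\ref{lem:tower} on both sides, with the same $v(\eta)$ and $\varphi_\eta$. We get $\langle g,Af\rangle=\|f\|^2\langle\Theta_1,\beta\rangle$. By \eqref{eq:theta}, the two products agree.

\medskip
\noindent{\bf Second case: $\beta=A'\beta_0\in\DC(N)$.} Here $\beta_0$ is an elliptic eigenvector on $N_X$, with $X\subsetneq Y$. By Lemma~\ref{lem:span}, $\langle\Theta_1,\beta\rangle=0$.

Consider a unipotent character of a proper $d$-split Levi subgroup of $\Mb_X$, and its Lusztig induction to $\Mb_X$. This is either orthogonal to the series of $(\Lb,\lambda)$, or equal to $\pm I_X(\Ind_{N_{X'}}^{N_X}\psi)$ for some flat $X'\supsetneq X$. Since $\beta_0$ vanishes on $N_{X'}$, all proper Lusztig restrictions of $I_X(\beta_0)$ vanish.

So $I_X(\beta_0)^\un$ is elliptic. It is zero or an eigenvector, by Lemma~\ref{lem:euler}. We have $I(\beta)^\un=A\,I_X(\beta_0)^\un$ and $\dim Y>\dim X$. Corollary~\ref{coro:van}, with the roles of $X$ and $Y$ exchanged, gives $\langle g,I(\beta)^\un\rangle=0$. Hence $\langle\Theta_2,\beta\rangle=0$ by \eqref{eq:theta}. This proves (c).

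\subsection{Proof of (d)}
Splitting off $V^W\times V^{*W}$, assume $V^W=0$. Let $C$ be the closure of a leaf of dimension $2r$. By Poisson commutativity, its images in $V/W$ and in $V^*/W$ have dimension at most $r$. Since $C$ is finite over their product, both have dimension $r$, and $C$ maps onto the product of their closures. These are cones, so $C$ contains a $\CM^\times$-fixed point.

We prove the covering statement by induction on $|\AC|$. Let $C$ be an irreducible component of $\ZC^\tau$.

If $C$ is a point, it is $\CM^\times$-fixed. Its family has a unique character of minimal $b$-invariant \cite[Theorem~7.4.1]{BR}, which is therefore $\tau$-stable. So $C=\{z_\rho\}$ for some unipotent $\rho$, and we conclude by (c).

Otherwise, a general $x\in C$ lies over some $v\neq0$, which is fixed by an element of $W\tau$. Changing $\Tb$, we may assume that $v\in X_\reg$ for a flat $X$ with $W_X\ne W$. By Lemma~\ref{lem:BE}, $x$ lifts to a point of $\ZC_X^\tau$ over $v$. By induction, this point lies in the closure of the leaf of a $d$-cuspidal pair $(\Lb,\lambda)$ of $\Mb_X$. The maps $\iota$ for $\Mb_X$ and for $\Gb$ are compatible, so $x\in\overline\SC_{\Lb,\lambda}$. There are finitely many such closures, hence one of them contains $C$.

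If two of the closures meet, their intersection is a union of leaves, and so contains a $\CM^\times$-fixed point. As $j$ is finite, (c) shows that the $\CM^\times$-fixed points of $\overline\SC_{\Lb,\lambda}$ are exactly the $z_{\rho_\psi}$. The description of the connected components follows. \qed

\section{Exceptional types}\label{sec:exc}

\boite{{\bf Hypothesis.} {\it In this section, $W$ is a Weyl group with $V^W=0$, the parameters are equal, and $\Gb$ is split. The leaves $\SC_{\Lb,\lambda}\subset\ZC$ are those for $d=1$.}}

The leaves of $\ZC^\tau$ are labelled by the conjugacy classes of pairs formed by a flat and a $\tau$-cuspidal point of its parabolic subgroup, after replacing $\tau$ by an element of $W\tau$ with the largest fixed space \cite[Theorem~A]{B1}. So classifying leaves amounts to classifying $\tau$-cuspidal points. We start with $\tau=1$. Types $A$, $B$, $D$ and $G_2$ are in \cite{BeT}.

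\begin{theo}\label{theo:cusp}
The cuspidal points of $\ZC$ are exactly the points attached to cuspidal Lusztig families. If $W$ is irreducible and exceptional, distinct Lusztig families have distinct points, except possibly that $\phi_{2100,20}$ lies over the cuspidal point in type $E_8$.
\end{theo}

\begin{proof}
By \cite[Theorem~A]{BeT} we may assume $W$ irreducible and exceptional. Its cuspidal family contains a cuspidal unipotent character, so it gives a cuspidal point by Theorem~\ref{theo:main}(a).

Conversely, $\eu$ is a multiple of the Poisson bracket of the two quadratic invariants, so it vanishes at every cuspidal point. By the character tables, $\Omega$ vanishes only on the cuspidal family and on $\phi_{2100,20}$ in type $E_8$ (see \cite{Ci}). If the latter does not lie over the point just found, it is alone in its Calogero--Moser family. Then $\Hb$ is locally Morita equivalent to $\Zb$ at its point, which is therefore smooth and not cuspidal.

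This proves the first claim, and the second claim at the cuspidal point. Any other $\CM^\times$-fixed point $o$ lies on a leaf $\SC_{\Lb,\lambda}$ with $\Lb$ a torus or of type $B_2$, $D_4$, $E_6$ or $E_7$. The number of simple $\Hb$-modules over a point is constant along leaves \cite[Theorem~4.2]{BG}. By \cite{BE}, it equals $1$, $3$, $3$, $5$ or $2$ respectively, the size of the family of $z_\lambda$. This is then the size of the Calogero--Moser family of $o$.

By Theorem~\ref{theo:main}(c), $o=z_\rho$ for some $\rho$ in the series of $(\Lb,\lambda)$. Lusztig's tables \cite{Lu} show that the family of such a $\rho$ contains at least that many characters of $W$. By Proposition~\ref{prop:fam}, the two families are equal.
\end{proof}

Now assume that $W$ has no component of type $D_n$ with $n\geq9$. This includes all parabolic subgroups of exceptional Weyl groups. Every cuspidal family of a parabolic subgroup then contains a cuspidal unipotent character, so every leaf of $\ZC$ is some $\SC_{\Lb,\lambda}$.

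Let $\tau$ be any element of finite order normalizing $W$, and let $o$ be fixed by $\tau$ and by $\CM^\times$. Among the unipotent characters over $o$, choose one, $\rho_\psi$, whose cuspidal support $(\Lb,\lambda)$ has maximal semisimple rank. Let $P$ be the Weyl group of $\Lb$ and $Y=V^P$.

\begin{theo}\label{theo:rank}
After multiplying $\tau$ by an element of $W$, we may assume that it normalizes $P$. It then fixes $\psi$. Let $\tilde\psi$ be an extension of $\psi$ to $N\rtimes\Gamma$. The leaf of $\ZC^\tau$ through $o$ has dimension twice the order of the pole at $\qb=1$ of
$$\frac1{|N|}\sum_{n\in N}\frac{\tilde\psi(n\tau)}{\det(1-\qb n\tau\mid Y^*)}.$$
In particular, $o$ is $\tau$-cuspidal if and only if this function is regular at $\qb=1$.
\end{theo}

\begin{proof}
By Theorem~\ref{theo:main}(c), the leaves whose closure contains $o$ are those of the series having a character over $o$. The smallest of them contains $o$, so $o\in\SC=\SC_{\Lb,\lambda}$. Hence $\tau$ preserves $\SC$, and so the conjugacy class of $P$.

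Once $\tau$ normalizes $P$, it fixes $z_\lambda$, the only cuspidal point of $P$. It then commutes with $\iota$, and permutes the polynomials $Q_K$ by \eqref{eq:rk1}. Each $N_K$ has order at most $2$, and in the usual labelling of Harish-Chandra series its trivial character corresponds to the larger root of $Q_K$. So $\tau$ preserves $a'$, and $j$ is $\tau$-equivariant.

The map $j$ is an isomorphism over the smooth locus $\SC$. Therefore $z_\psi$ is a smooth $\tau$-fixed point, and $\psi$ is $\tau$-stable. The attracting set $\Lambda$ of $z_\psi$ is an affine space, and the module $\varepsilon\Delta(\psi)$ is free of rank one over $\CM[\Lambda]$ \cite{Be2}. The displayed function is the graded trace of $\tau$ on this module. Its pole at $\qb=1$ thus has order $\dim\Lambda^\tau$. Finally, $T_o\SC$ is the sum of the tangent space of $\Lambda$ and its dual, and the Poisson bracket of $\ZC^\tau$ has rank $\dim(T_o\SC)^\tau$ at $o$.
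\end{proof}

\begin{exemple}
In type $E_8$, the variety $\ZC$ has five leaves, of dimensions $16$, $8$, $4$, $2$ and $0$. The normalized closures of the middle three are the Calogero--Moser spaces of $F_4$, $G_2$ and $A_1$, with parameters $(4,1)$, $(9,1)$ and $15$.

For $d=30$, the exponents $m_\theta$ come from Lusztig's eigenvalues of Frobenius on the Coxeter variety \cite{Lu2}. The normalization of the two-dimensional component of $\ZC^\tau$ is the surface
$$xy=E^{10}(E^2-15^2)^2(E^2-30^2)^4(E^2-60^2)^2(E^2-90^2)(E^2-120^2),$$
where $E$ is the Euler element.\finl
\end{exemple}

\end{document}
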